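\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{nota}[prop]{Notation}

\newcommand{\bA}{\mathbb A}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\fM}{\mathfrak M}
\newcommand{\bc}{\mathbf c}
\newcommand{\bn}{\mathbf n}
\newcommand{\sA}{\mathsf A}
\newcommand{\sH}{\mathsf H}
\newcommand{\sK}{\mathsf K}
\newcommand{\sS}{\mathsf S}
\newcommand{\sZ}{\mathsf Z}
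\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Campana points with prescribed boundary contact]
{Campana points with prescribed boundary contact on compactifications of unipotent homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G50; 11G35; 14G05; 22E25}
\keywords{Campana points; unipotent groups; nilmanifolds}

\begin{abstract}
On an equivariant compactification of a unipotent homogeneous space over a number field, we count the rational points whose intersection with the boundary is prescribed at every place outside a fixed finite set. We give a necessary and sufficient condition for their equidistribution, with a power saving. Summing over the intersections gives the log Manin asymptotic with a power saving, for every big line bundle, for klt Campana points, weak Campana points and more general $\fM$-points. This strengthens a theorem of Xiao on the Heisenberg group.
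\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Manin's conjecture \cite{FMT} predicts the number of rational points of bounded height on a Fano variety. Chambert-Loir and Tschinkel \cite{CLT02} proved it for equivariant compactifications of vector groups. Shalika and Tschinkel treated biequivariant compactifications of the Heisenberg group \cite{ST04} and of all unipotent groups \cite{ST16}, and Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT} recently removed the need for the second action. Pieropan, Smeets, Tanimoto and V\'arilly-Alvarado \cite{PSTVA} formulated a version of the conjecture for Campana points. They proved it for vector groups when the adjoint divisor is rigid, and in further cases under technical assumptions. Xiao \cite{Xiao} extended the rigid case to biequivariant compactifications of the Heisenberg group over $\bQ$.

Each of these counts is a sum over the possible denominators of a point, that is, over its possible intersections with the boundary. In this paper we prove an asymptotic formula for the individual terms of the sum. For symmetric varieties, results of this kind are due to Benoist and Oh \cite{BO}.

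Throughout, $F$ is a number field with adele ring $\bA$, $G$ is a unipotent group over $F$, and $U=M_0\backslash G$ is a homogeneous space of dimension $r\geq1$. We let $X$ be a smooth projective variety with a right action of $G$ which contains $U$ as a dense orbit. We assume that $D=X\setminus U=\bigcup_{\alpha\in\cA}D_\alpha$ is a strict normal crossings divisor. The variety $U$ is an affine space. Its invariant volume form $\omega$ has divisor $-\sum\kappa_\alpha D_\alpha$ and defines the Tamagawa measure on $U(\bA)$.

\subsection{Campana orbifolds and Campana points}
Integers $m_\alpha\geq1$ define a klt Campana orbifold $(X,D_\varepsilon)$, where $D_\varepsilon=\sum\varepsilon_\alpha D_\alpha$ and $\varepsilon_\alpha=1-1/m_\alpha$. Fix a finite set $S_0$ of places containing the archimedean ones, and a regular proper flat model $\mathcal X$ of $X$ over $\cO_{F,S_0}$. For $v\notin S_0$ and $x\in U(F_v)$, let $\bn_v(x)\in\bZ_{\geq0}^{\cA}$ be the vector of intersection multiplicities of $x$ with the closures $\mathcal D_\alpha$ of the $D_\alpha$. Following Moerman \cite{Moe}, for a set $\fM\subset\bZ_{\geq0}^{\cA}$ containing $0$ we put
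\[
U(F)_\fM=\{x\in U(F):\bn_v(x)\in\fM\text{ for all }v\notin S_0\}.
\]
We obtain the \emph{Campana points} by requiring each $n_\alpha$ to be $0$ or at least $m_\alpha$, and the \emph{Darmon points} by requiring $m_\alpha\mid n_\alpha$. We obtain the \emph{weak Campana points} by requiring $\sum_{\varepsilon_\alpha>0}n_\alpha/m_\alpha$ to be $0$ or at least $1$. In all three cases $\fM$ is \emph{proper}, meaning that it contains a positive multiple of each standard basis vector.

\subsection{Contact cycles}
A \emph{type} is a pair $c=(Z,\bn)$, where $\bn\in\bZ_{\geq0}^{\cA}$ and $Z$ is an irreducible component, over $F$, of $\bigcap_{n_\alpha>0}D_\alpha$. The trivial type is $(X,0)$. Let $t_\alpha$ be local equations of the divisors containing $Z$. The \emph{pole order} $d_c(u)$ of $u\in F[U]$ is the least $d\geq0$ such that $u$ is an $\cO_{X,Z}$-linear combination of Laurent monomials $\prod t_\alpha^{\nu_\alpha}$ with $\langle\bn,\nu\rangle\geq-d$. For $Z=D_\alpha$ it is $n_\alpha$ times the usual pole order.

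Let $S\supset S_0$ be a large finite set of places and $F_S=\prod_{v\in S}F_v$. For $v\notin S$, with residue field $k_v$ of size $q_v$, let $B_v(c)$ be the set of $x\in U(F_v)$ with $\bn_v(x)=\bn$ which reduce into the closure of $Z$. These sets partition $U(F_v)$.

\begin{defi}
A \emph{contact cycle} is a family $\bc=(c_v)_{v\notin S}$ of types, almost all trivial. We put
\begin{gather*}
U(F)_\bc=\{x\in U(F):x\in B_v(c_v)\text{ for all }v\notin S\},\\
\Vol(\bc)=\prod_{v\notin S}\Vol B_v(c_v),\qquad
Q(\bc)=\min_{u\in F[U]\setminus F}\ \prod_{v\notin S}q_v^{\,d_{c_v}(u)}.
\end{gather*}
\end{defi}

The volumes are given explicitly by \eqref{volume}. The number $Q(\bc)$ is the norm of the smallest denominator which the cycle allows to a nonconstant polynomial. For example, if $X=\mathbb P^r$, then $U(F)_\bc$ consists of the points with a given exact denominator ideal, and $Q(\bc)$ is the norm of that ideal.

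\subsection{A log Manin conjecture}
A big class on $X$ has the form $L=\sum\lambda_\alpha D_\alpha$ with all $\lambda_\alpha>0$. Let $\sH$ be the height given by a smooth adelic metric on $L$, and put
\[
\mathsf N(\fM,T)=\#\{x\in U(F)_\fM:\sH(x)\leq T\}.
\]
For Campana points, \cite[Conjecture 1.1]{PSTVA} with the boundary as exceptional set predicts that $\mathsf N(\fM,T)$ is asymptotic to a constant times $T^a(\log T)^{b-1}$, where
\begin{equation}\label{campana}
a=\max_\alpha\frac{\kappa_\alpha-\varepsilon_\alpha}{\lambda_\alpha},\qquad
b=\#\{\alpha:a\lambda_\alpha=\kappa_\alpha-\varepsilon_\alpha\}.
\end{equation}
Xiao \cite[Theorem 1.3]{Xiao} proves this when $F=\bQ$, $X$ is a biequivariant compactification of the Heisenberg group, $aL+K_X+D_\varepsilon$ is rigid, and the closure of a certain subgroup meets the boundary well \cite[Assumption 6.1]{Xiao}. Moerman \cite[Conjecture 1.4]{Moe} has extended the conjecture to proper sets $\fM$.

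\subsection{Main results in this paper}
For a Lipschitz function $f$, let $\|f\|$ be the sum of its supremum norm and its Lipschitz constant. For a compact set $\Omega\subset U(F_S)\cong F_S^r$ and a cycle with $\Vol(\bc)>0$, define the discrepancy
\[
\Disc_\Omega(\bc)=\sup_f\Bigl|\frac1{\Vol(\bc)}\sum_{x\in U(F)_\bc}f(x)-\int_{U(F_S)}f\Bigr|,
\]
where $f$ runs over the functions supported in $\Omega$ with $\|f\|\leq1$. If $\Vol(\bc)=0$, then $U(F)_\bc$ is empty.

\begin{theo}\label{main1}
For every sufficiently large $S$ there is $\delta>0$ with the following property. If $\Omega\subset U(F_S)$ is compact with nonempty interior, then every contact cycle with $\Vol(\bc)>0$ satisfies
\[
Q(\bc)^{-1}\ll_\Omega\Disc_\Omega(\bc)\ll_\Omega Q(\bc)^{-\delta}.
\]
In particular, the discrepancy tends to $0$ along a sequence of cycles if and only if $Q(\bc)\to\infty$.
\end{theo}

There is no restriction on the number of places in the cycle, on the strata or on the multiplicities. Theorem \ref{cellcount} is a more general version, in which the points may also approach the boundary at the places of $S$.

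As an example, choose distinct places $v_\alpha\notin S$. Ask for contact of order exactly $m_\alpha$ with $D_\alpha$ alone at $v_\alpha$, and for integrality at all other places outside $S$. Then $Q(\bc)\geq\min_\alpha q_{v_\alpha}^{m_\alpha}$. So if these conditions are locally soluble and the places are large, such Campana points exist in any given nonempty open subset of $U(F_S)$.

We now sum over the cycles. For a proper set $\fM$ put
\begin{equation}\label{defa}
a=\max_{(Z,\bn)}\frac{1+\sum_\alpha(\kappa_\alpha-1)n_\alpha}{\sum_\alpha\lambda_\alpha n_\alpha},
\end{equation}
where $(Z,\bn)$ runs over the nontrivial types with $\bn\in\fM$. We shall see that the maximum is attained on a finite set $\cC$ of types, and we put $b=\#\cC$. The functions $u$ with $d_c(u)=0$ for all $c\in\cC$ form the coordinate ring of a homogeneous space $Y_\cC$ of $G$. Let $U_y$ be the fibre of $U\to Y_\cC$ over $y$, with its Tamagawa measure. Let $\mathbf 1_\fM$ be the indicator function on $U(\bA)$ of the conditions defining $U(F)_\fM$.

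\begin{theo}\label{main2}
Let $\fM$ be proper with $U(F)_\fM\neq\varnothing$, and let $L$ be big. There are $\delta>0$ and a polynomial $P$ of degree $b-1$ such that
\[
\mathsf N(\fM,T)=T^aP(\log T)+O(T^{a-\delta}).
\]
The leading coefficient of $P$ is $\Theta/(a\,(b-1)!)$, where
\[
\Theta=\sum_{y\in Y_\cC(F)}\ \lim_{s\to a^+}(s-a)^b\int_{U_y(\bA)}\mathbf 1_\fM\,\sH^{-s},\qquad 0<\Theta<\infty.
\]
For Campana points, $a$ and $b$ are given by \eqref{campana}, and $Y_\cC$ is a point if $aL+K_X+D_\varepsilon$ is rigid.
\end{theo}

Theorem \ref{main2} contains \cite[Theorem 1.3]{Xiao}, with the same constant. It removes all the hypotheses of that theorem listed above, and it adds the lower order terms and a power saving. For Darmon points and weak Campana points the exponents are those predicted in \cite{Moe}. Weak Campana points were left open in \cite{PSTVA} even for vector groups. For rational points, a constant which is a sum over fibres appears in \cite{CLT02} and \cite[\S10]{TTT}.

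One might hope for square root cancellation in Theorem \ref{main1}, or at least for an exponent depending only on $G$ and $F$. This is false, already for the Heisenberg group.

\begin{theo}\label{main3}
For every integer $d\geq1$ there is a smooth projective biequivariant compactification of the Heisenberg group over $\bQ$, with strict normal crossings boundary, for which the exponent in Theorem \ref{main1} must satisfy $\delta\leq2/d$.
\end{theo}

\begin{rema}
We do not determine the best $\delta$ for a given $X$. Theorem \ref{main1} involves no klt hypothesis, but we sum over the cycles only for proper $\fM$. Thus we do not treat the dlt counting function of \cite[Theorem 1.4]{Xiao}.
\end{rema}

The proof uses no spectral expansion. After smoothing as in \cite{DRS}, we have to integrate a period of a function on $G(F)\backslash G(\bA)$ over the adelic set defined by $\bc$. We sweep out this set by arcs which, modulo a compact subgroup, are polynomial of bounded degree. To these we apply the equidistribution theorem of Green and Tao \cite{GT}. This works in the directions where the denominators are largest (\S\ref{sec:one}), and an induction over the quotients of $U$ deals with the other directions (\S\ref{sec:two}). For Theorem \ref{main2} we split the height zeta function into alternating sums over quotients, modelled on the Efron--Stein decomposition \cite{ES}.

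\section{Geometry of compactifications of unipotent homogeneous spaces}

A \emph{quotient} of $U$ is a variety $Y=M\backslash G$ with $M\supset M_0$. We regard $F[Y]$ as a subring of $F[U]$. Recall that closed subgroups $M'\subset M$ of $G$ are connected. Mal'cev coordinates identify $M'\backslash M$ with an affine space and give a polynomial section of $M\to M'\backslash M$. The closed orbit theorem is used for the same purpose as below in \cite[\S10]{TTT}.

\begin{lemm}\label{quotient}
Every $G$-stable subalgebra of $F[U]$ is the coordinate ring of a quotient.
\end{lemm}
\begin{proof}
The subalgebra is a union of finite dimensional $G$-stable subspaces $V$. The image of the evaluation map $U\to V^*$ is an orbit $M_V\backslash G$. Orbits of unipotent groups on affine varieties are closed \cite[Theorem 2]{Ros}, so $V$ generates $F[M_V\backslash G]$. The connected groups $M_V$ decrease as $V$ grows, so they stabilize.
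\end{proof}

A \emph{chart} is an affine open set $W\subset X$, with an \'etale map $t=(t_1,\dots,t_r)$ to affine space and a set $A\subset\{1,\dots,r\}$, such that:
\begin{itemize}
\item the $t_i$ with $i\in A$ are equations of the components of $D\cap W$, and the other $t_i$ are units;
\item for each $I\subset A$ the stratum $\{t_i=0\text{ for }i\in I\}$ is nonempty and irreducible.
\end{itemize}
Every closed point lies in a chart: take local parameters adapted to $D$, add $1$ to those which do not define a component of $D$, and shrink. We fix a finite cover of $X$ by charts and put $\theta_i=t_i\,\partial/\partial t_i$. The vector fields coming from $\Lie G$ are tangent to $D$, so they are $F[W]$-linear combinations of the $\theta_i$.

The next lemma rests on the fact that ideals stable under logarithmic derivations are monomial; compare \cite{ATW}.

\begin{lemm}\label{monomial}
Let $u\in F[U]$ be nonconstant, and let $J_u$ be the $F[W]$-module generated by the derivatives $\theta^ku$ with $|k|\geq1$. Then $J_u$ contains $1$ and $u$, and it is generated by finitely many monomials $t^\nu$ with $\nu\in\bZ^A$. The same holds over any regular extension of $F$.
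\end{lemm}
\begin{proof}
The $\theta_i$ do not increase pole orders, so $J_u$ is finitely generated. The Lie algebra of $G$ acts locally nilpotently on $F[U]$, and its invariants are the constants. A nonzero iterated derivative of $u$ of maximal order is therefore constant. Hence $1\in J_u$.

Let $p\in W$ be a closed point and $I=\{i:t_i(p)=0\}$. The completed local ring at $p$ is $k(p)[[t_I,z]]$, with $z_j=t_j-t_j(p)$ for $j\notin I$. The completion $\widehat J$ of $J_u$ is closed, and it is stable under the $\theta_i$ and the $\partial/\partial z_j$. Polynomials in the $\theta_i$, $i\in I$, separate the terms $a_\nu(z)t_I^\nu$ of an element of $\widehat J$ to any order. Some $z$-derivative of a nonzero $a_\nu$ is a unit. So $\widehat J$ is generated by monomials in $t_I$. It contains the terms of $u$ with $\nu\neq0$ because it contains the $\theta_iu$, and it contains the remaining term because $1\in\widehat J$. By faithful flatness, the stalk of $J_u$ at $p$ contains $u$ and is generated by monomials in $t_I$.

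Take monomials generating the stalk at a point with $I=A$, and let $J'$ be the $F[W]$-module they generate. Then $J'$ and $J_u$ agree near that point, hence at the generic point of every stratum. A stalk generated by monomials in $t_I$ is determined by its localization at the generic point of $\{t_I=0\}$. So $J'=J_u$. Over a regular extension the strata remain irreducible, and the same proof applies.
\end{proof}

\begin{lemm}\label{classes}
Let $V\subset F[U]$ be a finite dimensional subspace with a fixed basis. There are an integer $N$ and a partition of $V\setminus F$ into finitely many \emph{classes} with the following property. For each class there is a polynomial $\Delta$ on $V$, with coefficients in $\cO_F$ and no zero on the class. For each class and chart there are a finite set $E\subset\bZ^A$ and elements $a_\nu,b_{\nu,k}\in F[V]\otimes F[W]$ such that, for all $u$ in the class,
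\begin{equation}\label{identities}
\Delta(u)\,u=\sum_{\nu\in E}a_\nu(u)\,t^\nu,\qquad
\Delta(u)\,t^\nu=\sum_{1\leq|k|\leq N}b_{\nu,k}(u)\,\theta^ku\quad(\nu\in E).
\end{equation}
\end{lemm}
\begin{proof}
Let $V'$ be an irreducible closed subvariety of the affine space $V$ whose rational points are dense and which does not consist of constants. Then $F(V')$ is a regular extension of $F$. Apply Lemma \ref{monomial} in every chart to the generic element of $V'$, and clear denominators. This gives \eqref{identities} on the class $\{u\in V'(F):\Delta(u)\neq0\}$. Start with $V'=V$, and use noetherian induction on the Zariski closure of the set of remaining rational points.
\end{proof}

From now on we also allow \emph{real types}, with $\bn\in\bR_{\geq0}^{\cA}$. When $Z$ meets a chart, we index $\bn$ by $1,\dots,r$, with $n_i=0$ for $i\notin A$. We write $|\bn|=\sum n_\alpha$.

\begin{coro}\label{poles}
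\begin{enumerate}
\item If $Z$ meets $W$, then $d_c(u)=\max_{\nu\in E}(-\langle\bn,\nu\rangle)$ in the notation of Lemma \ref{classes}. In particular, the function $c\mapsto d_c(u)$ depends only on the class of $u$, and $d_c(u)\ll_u|\bn|$.
\item We have $d_c(uu')\leq d_c(u)+d_c(u')$, and $\{u:d_c(u)\leq d\}$ is a $G$-stable subspace for $d\geq0$.
\item There are finitely many submersions $u_1,\dots,u_l\in F[U]$ such that, for every nonconstant $u$, some $u_i$ satisfies $d_c(u_i)\leq d_c(u)$ for all $c$.
\item No nonzero $u\in F[U]$ vanishes along a divisor $D_\alpha$. The $D_\alpha$ generate the effective cone, and $\kappa_\alpha\geq1$.
\end{enumerate}
\end{coro}
\begin{proof}
The $\theta_i$, and hence $\Lie G$, preserve the modules used to define $d_c$. Together with \eqref{identities} and $1\in J_u$, this gives (1) and (2).

The functions whose first derivatives along $\Lie G$ are all constant form a finite dimensional space. Its nonconstant elements are submersions. By nilpotence, one of them is an iterated derivative of $u$, possibly of order zero. So in (3) we may take one element from each class of this space.

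The first claim in (4) follows from $1\in J_u$. It implies the second because $U$ is an affine space. Finally, evaluate $\omega$ on $r$ generically independent vector fields from $\Lie G$. The result is a nonzero element of $F[U]$ of order at least $1-\kappa_\alpha$ along $D_\alpha$. Hence $\kappa_\alpha\geq1$.
\end{proof}

\section{Polynomial orbits in the adelic setting}

\begin{nota}\label{convention}
At a finite place, $\varpi_v$ is a uniformizer and $|\varpi_v|_v=q_v^{-1}$. At an archimedean place, $|\cdot|_v$ is the usual modulus. We use maximum norms on vectors and matrices. We embed $G$ in a group of unitriangular matrices. Let $\sK(q)$ be the group of elements of $\prod_{v\nmid\infty}G(\cO_v)$ congruent to $1$ modulo the positive integer $q$, and let $\sK^S=\prod_{v\notin S}G(\cO_v)$. For a subgroup $M$, the compact space $[M]=M(F)\backslash M(\bA)$ has Tamagawa volume $1$.

Each result below involves finitely many varieties, maps and identities over $F$, chosen independently of $S$. We take $S$ so large that all of them spread out over $\cO_{F,S}$ with the same properties. The letter $C$ denotes positive constants which may change from line to line. These and the implied constants may depend on the fixed data and on $S$. They never depend on a place outside $S$, on a type or on a point.
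\end{nota}

A function $\varphi$ on $[M]$ has \emph{complexity at most $R$} if $|\varphi|\leq1$, if it is right invariant under $M(\bA)\cap\sK(q)$ for some $q\leq R$, and if
\[
|\varphi(gk)-\varphi(g)|\leq R\max_{v\mid\infty}|k-1|_v\qquad(k\in M(F_\infty)).
\]
For $M'\subset M$, its period $\varphi^{M'}(g)=\int_{[M']}\varphi(mg)\,\mathrm dm$ is a function on $(M'\backslash M)(\bA)$.

We use the following theorem. It is the case of equal sides of \cite[Theorem 8.6]{GT}, proved in the erratum to that paper, and we keep the terminology of \cite{GT}.

\begin{theo}[Green--Tao]\label{greentao}
Let $\mathcal G/\Gamma$ be a nilmanifold with an $R$-rational Mal'cev basis adapted to a filtration $\mathcal G_\bullet$, where $R>2$. Let $g\in\mathrm{poly}(\bZ^k,\mathcal G_\bullet)$. Suppose that, for some Lipschitz function $\Phi$, the mean of $\Phi(g(j)\Gamma)$ over $j\in\{1,\dots,J\}^k$ differs from $\int\Phi$ by more than $\|\Phi\|/R$. Then there is a nonzero homomorphism $\chi:\mathcal G\to\bR$, given in Mal'cev coordinates by a linear form with integer coefficients of size $O(R^C)$, such that
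\[
\chi(g(j))=\sum_i\alpha_i\binom ji,\qquad\|\alpha_i\|_{\bR/\bZ}\ll R^CJ^{-|i|}\quad(i\neq0).
\]
The constants depend only on $k$, $\dim\mathcal G$ and the degree of the filtration.
\end{theo}

Let $M'\subset M$ be subgroups of $G$. Fix a basis of the space $\mathsf X(M,M')$ of homomorphisms $M\to\mathbb G_a$ which are trivial on $M'$. An element of a vector space with a fixed basis is \emph{integral} if its coordinates lie in $\cO_F$. Its \emph{size} is the largest archimedean absolute value of a coordinate.

Let $\Box_v=\cO_v^r$ for finite $v$. For archimedean $v$, let $\Box_v$ be the unit cube in the real coordinates of $F_v^r$. Give $\Box=\prod\Box_v$ the uniform probability measure. The \emph{degree} of a polynomial map $P$ into $M$ is the degree of $\log P$. For a polynomial $p$ over $F_v$, let $\osc_v(p)$ be the maximum of $1$ and the absolute values of its nonconstant coefficients.

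\begin{lemm}\label{adelic}
Let $P_v:F_v^r\to M(F_v)$ be polynomial maps of degree at most $N_1$, with $P_v=1$ for almost all $v$. Let $\varphi$ be a function on $[M]$ of complexity at most $R$, where $R>2$. Suppose that $P=(P_v)$ satisfies
\[
\Bigl|\int_\Box\varphi^{M'}(P(\tau))\,\mathrm d\tau-\int_{[M]}\varphi\Bigr|>\frac1R.
\]
Then there is a nonzero integral $\ell\in\mathsf X(M,M')$ of size $O(R^C)$ with $\prod_v\osc_v(\ell\circ P_v)\ll R^C$. The constants depend only on $M'$, $M$ and $N_1$.
\end{lemm}
\begin{proof}
Choose a Mal'cev basis of $\Lie M$ over $\bQ$ adapted to the lower central series. Multiply it by a fixed integer, so that the group law has integer coefficients in coordinates of the second kind and so that the group $\sK'(q)$ with coordinates in $q\widehat\bZ$ lies in $\sK(q)$ for all $q$. Put $\Gamma(q)=M(F)\cap\sK'(q)$. By strong approximation, for some $q\leq R$ we may regard $\varphi$ as a function on $\Gamma(q)\backslash M(F_\infty)$. The basis multiplied by $q$ is an $O(q)$-rational Mal'cev basis for $\Gamma(q)$. It defines $1/q$ times the metric of the original basis, so $\varphi$ has Lipschitz norm $O(R^2)$ for it.

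Write $P=(P_\infty,P_{\mathrm{fin}})$. The image of $\Box$ is compact, so the functions $m\mapsto\varphi(mP(\tau))$ on $[M']$ are invariant under a common open subgroup of the finite adelic points of $M'$. Let $m(\cdot)$ be Mal'cev coordinates on $M'(F_\infty)$, chosen as above. For every sufficiently divisible integer $q'$ we then have
\[
\varphi^{M'}(P(\tau))=\int\varphi\bigl(m(q'z)P(\tau)\bigr)\,\mathrm dz,
\]
where $z$ runs over the unit cube.

Since $F$ is dense in the finite adeles, we can approximate the coefficients of $\log P_{\mathrm{fin}}$ by those of $\log\widetilde P$, where $\widetilde P$ is defined over $F$ and has degree at most $N_1$. We do this so closely that $\widetilde P^{-1}P_{\mathrm{fin}}$ maps $\prod_{v\nmid\infty}\Box_v$ into $\sK'(q)$, and so that $\ell\circ\widetilde P-\ell\circ P_v$ has coefficients in $\cO_v$ for every finite $v$ and every integral $\ell$. Identify $\cO_F^r$ with a power of $\bZ$, and put
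\[
g_J(j_1,j_2,j_3)=\widetilde P(j_1)^{-1}\,m(q'j_2/J)\,P_\infty(j_3/J)\in M(F_\infty).
\]
By the left invariance of $\varphi$, the mean of $\varphi(g_J(j))$ over the cube of side $J$ tends to $\int_\Box\varphi^{M'}(P(\tau))\,\mathrm d\tau$ as $J\to\infty$.

The maps $g_J^{-1}$ have bounded degree. They are therefore polynomial sequences for the filtration obtained by repeating each term of the lower central series a bounded number of times. For all large $J$, Theorem \ref{greentao} applies with $O(R^3)$ in place of $R$. The resulting $\chi$ lies in a finite set independent of $q'$ and $J$, so one $\chi$ works for infinitely many $J$. The variables separate in
\[
\chi(g_J(j))=-\chi(\widetilde P(j_1))+\chi(m(q'j_2/J))+\chi(P_\infty(j_3/J)).
\]
For a fixed real polynomial $p=\sum p_iz^i$, the coefficient of $\binom ji$ in $p(j/J)$ is $(i!\,p_i+o(1))J^{-|i|}$. Letting $J\to\infty$, we obtain three conclusions:
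\begin{itemize}
\item $\chi\circ\widetilde P$ has integer nonconstant coefficients in the binomial basis;
\item the coefficients of $\chi(m(q'z))$ are $O(R^C)$;
\item the nonconstant coefficients of $\chi\circ P_\infty$ are $O(R^C)$.
\end{itemize}
If $q'$ was taken large enough, the second conclusion forces $\chi$ to vanish on $M'(F_\infty)$. A fixed integer multiple of $q\chi$ is then $\mathrm{Tr}_{F/\bQ}\circ\ell$, where $\ell\in\mathsf X(M,M')$ is nonzero, integral and of size $O(R^C)$.

The linear map $p\mapsto\mathrm{Tr}\circ p$ is injective on polynomials without constant term, both over $F$ and over $F_\infty$. Indeed, over $\mathbb C$ the conjugates of $p$ involve independent variables. So $\osc_v(\ell\circ P_v)\ll R^C$ for $v\mid\infty$, and the nonconstant coefficients of $\ell\circ\widetilde P$ lie in a fixed fractional ideal. The latter gives $\prod_{v\nmid\infty}\osc_v(\ell\circ P_v)\ll1$.
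\end{proof}

\section{Local estimates}

\subsection{Places not in $S$}\label{good}
Let $v\notin S$ and $c=(Z,\bn)$. The set $B_v(c)$ is compact, open and stable under $G(\cO_v)$. Assign to each point of $\mathcal X(k_v)$ a chart whose model $\cW$ contains it. By Hensel's lemma, $t$ maps the corresponding residue class bijectively to a residue class in $\cO_v^r$. The measure becomes $\prod_{i\in A}|t_i|_v^{-\kappa_i}\,\mathrm dt$. Let $Z^\circ$ be the complement in $Z$ of the $D_\alpha$ with $n_\alpha=0$. We obtain the formula, familiar from \cite{CLT02},
\begin{equation}\label{volume}
\Vol B_v(c)=\frac{\#Z^\circ(k_v)}{q_v^{\dim Z}}\,(1-q_v^{-1})^{r-\dim Z}\,q_v^{\sum(\kappa_\alpha-1)n_\alpha}.
\end{equation}

We move a point $x\in B_v(c)$ inside its residue class in two ways. For $w\in(\varpi_v\cO_v)^r$, define $x[w]$ by
\[
t_i(x[w])=t_i(x)(1+w_i).
\]
Next, since $t$ is \'etale, there is a unique $\widetilde x(z)\in\cW(\cO_v[[z]])$ with the same reduction as $x$ such that
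\[
t_i(\widetilde x(z))=t_i(x)\,(z/\varpi_v)^{n_i}.
\]
It satisfies $\widetilde x(\varpi_v)=x$. For fixed $w$ and fixed $\tau_1\in\cO_v^\times$, the maps $x\mapsto x[w]$ and $x\mapsto\widetilde x(\varpi_v/\tau_1)$ are measure preserving bijections of $B_v(c)$. If $u\in F[U]$ belongs to the fixed data, then $\Delta(u)$ is a unit outside $S$, and the first identity in \eqref{identities} gives
\begin{equation}\label{formal}
u(\widetilde x(z))\in z^{-d_c(u)}\cO_v[[z]],\qquad|u(x)|_v\leq q_v^{\,d_c(u)}.
\end{equation}

\begin{lemm}\label{probability}
Let $V$ be as in Lemma \ref{classes}. Let $u\in V$ be integral and nonconstant, and suppose that $v\nmid\Delta(u)$. The set of $x\in B_v(c)$ with $|u(x)|_v<q_v^{\,d_c(u)}$ has measure $O(q_v^{-1}\Vol B_v(c))$, uniformly in $u$.
\end{lemm}
\begin{proof}
Take a chart meeting $Z$. Let $\cW'$ be the base change of $t:\cW\to\mathbf A^r$ over $\cO_v$ along the map $\mathbb G_m^r\to\mathbf A^r$, $(t_i')\mapsto(\varpi_v^{n_i}t_i')$. Then $\cW'$ is \'etale over $\mathbb G_m^r$, the $\theta_i$ are derivations on it, and $\cW'(\cO_v)=B_v(c)\cap\cW(\cO_v)$. Its special fibre is the product of $(Z^\circ\cap W)_{k_v}$ and a torus. Each residue class of $\cW'(\cO_v)$ has measure $q_v^{-r+\sum(\kappa_\alpha-1)n_\alpha}$.

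Put $d=d_c(u)$. By the first identity in \eqref{identities}, $\varpi_v^du$ is regular on $\cW'$, and its reduction $\bar u$ has bounded degree. Use the second identity for a $\nu$ with $\langle\bn,\nu\rangle=-d$. It shows that the derivatives of $\bar u$ generate the unit ideal. So $\bar u$ vanishes identically on no component of the special fibre, and it has $O(q_v^{r-1})$ zeros over $k_v$.

If $B_v(c)$ is nonempty, the smooth scheme $Z^\circ_{k_v}$ has a rational point, hence a geometrically irreducible component. Then $\#Z^\circ(k_v)\gg q_v^{\dim Z}$ by the Lang--Weil estimates \cite{LW}. We conclude by \eqref{volume} and by summing over the charts.
\end{proof}

\subsection{Places in $S$}\label{bad}
For $v\in S$ choose compact sets $\Omega_{W,v}\subset W(F_v)$ whose interiors cover $X(F_v)$. For $\xi\in\Omega_{W,v}\cap U(F_v)$, let $\xi*w$ be the point near $\xi$ with
\[
t_i(\xi*w)=t_i(\xi)(1+w_i).
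\]
By the inverse function theorem and compactness, there is a small $\rho_0>0$, independent of $\xi$, with the following property. The map $w\mapsto\xi*w$ is given by power series which converge on the polydisc $|w|_v\leq4\rho_0$ over $\overline{F}_v$, and its values lie in a fixed bounded subset of $W$.

On $W$, the form $\omega$ is a unit times a monomial times $\bigwedge\mathrm dt_i/t_i$. So the density of the measure in the coordinates $w$, divided by its value at $0$, is bounded above and below and is Lipschitz, uniformly in $\xi$. Since $G$ preserves each $D_\alpha$, the function $t_i(xg)/t_i(x)$ is regular near $W\times\{1\}$ and equals $1$ on it. Hence, for $|w|_v\leq3\rho_0$ and $g\in G(F_v)$ close to $1$,
\begin{equation}\label{action}
(\xi*w)g=\xi*w',\qquad|w'-w|_v\ll|g-1|_v,
\end{equation}
uniformly in $\xi$.

Put $B_v(\xi)=\{\xi*w:w\in F_v^r,\ |w|_v\leq\rho_0\}$. For $x=\xi*w_0$ in this set, write $x[w]=\xi*(w_0+w)$. We attach to $\xi$ the real type with $n_i=\max(0,-\log|t_i(\xi)|_v)$ for $i\in A$, whose stratum is the one meeting $W$. For fixed $\nu$ we have $|t^\nu|_v\asymp e^{-\langle\bn,\nu\rangle}$ on the whole polydisc.

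\subsection{Cells}
A \emph{cell} is a set
\[
B=\prod_vB_v=\prod_{v\in S}B_v(\xi_v)\times\prod_{v\notin S}B_v(c_v)\subset U(\bA),
\]
where $(c_v)_{v\notin S}$ is a contact cycle. For $v\in S$ let $c_v$ be the real type of $\xi_v$. A \emph{test function} on $B$ is a function $f$ which vanishes outside $B$ and equals $f_0(w)$ at the points of $B$ with $S$-component $\xi*w$. Here $f_0$ is a Lipschitz function on $F_S^r$ supported in $|w|\leq\rho_0$. We put $\|f\|=\|f_0\|$. For $u\in F[U]$ put
\[
h_v(u)=\begin{cases}d_{c_v}(u)\log q_v&v\notin S,\\ d_{c_v}(u)&v\in S,\end{cases}
\qquad h(u)=\sum_vh_v(u).
\]

\begin{lemm}\label{taylor}
For $x\in B_v$ write $u(x[w])=\sum_ku_kw^k$.
\begin{enumerate}
\item Let $u$ belong to the fixed data. Then $|u_k|_v\leq e^{h_v(u)}$ if $v\notin S$, and $|u_k|_v\ll\rho_0^{-|k|}e^{h_v(u)}$ if $v\in S$.
\item Let $u\in V$ be integral, nonconstant and of size at most $R$. There are numbers $0<\Delta_v\leq1$ with $\prod_v\Delta_v\gg R^{-C}$ such that
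\[
\max_{1\leq|k|\leq N}|u_k|_v\geq\Delta_v\,e^{h_v(u)}\qquad\text{for all $v$ and all $x\in B_v$.}
\]
\end{enumerate}
\end{lemm}
\begin{proof}
By Corollary \ref{poles}(1), $\max_{\nu\in E}|t^\nu(x)|_v$ equals $e^{h_v(u)}$ for $v\notin S$ and is comparable to it for $v\in S$. Part (1) follows from the first identity in \eqref{identities}. Outside $S$ the series $a_\nu(x[w])(1+w)^\nu$ have integral coefficients, and in $S$ we use Cauchy's estimate.

For $1\leq|k|\leq N$, the number $\theta^ku(x)$ is a linear combination of the $u_{k'}$ with $1\leq|k'|\leq N$. Its coefficients are bounded, and they are integers if $v\notin S$. The second identity in \eqref{identities} therefore gives the inequality in (2), with $\Delta_v=|\Delta(u)|_v$ for $v\notin S$ and $\Delta_v\gg R^{-C}\min(1,|\Delta(u)|_v)$ for $v\in S$. Since $\Delta(u)$ is a nonzero algebraic integer whose conjugates are $O(R^C)$, the product formula bounds $\prod\Delta_v$ from below.
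\end{proof}

Fix a finite set of generators of $F[Y]$ for each quotient $Y$. Let $h_v(Y)$ be the maximum of $h_v$ on this set, with $h_v(Y)=0$ if $Y$ is a point, and put $h(Y)=\sum_vh_v(Y)$. By Corollary \ref{poles}(2), $h_v(u)\ll h_v(Y)$ uniformly for $u$ in any finite dimensional subspace of $F[Y]$.

\section{Period integrals I}\label{sec:one}

Let $M_0\subset M'\subsetneq M$, and put $U'=M'\backslash G$ and $Y=M\backslash G$. Let $\pi$ denote the projection to $Y$. Choose a polynomial section $\sigma:Y\to G$ and a polynomial map $\mu:U'\to M$ such that
\[
x=M'\mu(x)\,\sigma(\pi x)\qquad(x\in U').
\]
We also regard $\mu$ as a map on $U$. For $\ell\in\mathsf X(M,M')$ put $u_\ell=\ell\circ\mu\in F[U']$. If $\ell\neq0$, then $u_\ell$ is not constant on the fibres of $\pi$, so $u_\ell\notin F[Y]$. We apply Lemma \ref{classes} to the space of all $u_\ell$, with the basis coming from $\mathsf X(M,M')$.

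In this section and the next, $f$ is a test function on a cell $B$, and $\varphi$ is a right $\sK^S$-invariant function on $[G]$ of complexity at most $\Lambda$.

\begin{prop}\label{onescale}
For every $\eta\in(0,1)$ there is $\delta>0$ with the following property. Put $h=h(U')$, and suppose that
\[
h(Y)+\log\Lambda\leq\delta h,\qquad h(u_\ell)\geq\eta h\quad\text{for all nonzero }\ell\in\mathsf X(M,M').
\]
Then
\[
\int_{U(\bA)}f\cdot(\varphi^{M'}-\varphi^M)\ll_\eta\|f\|\Vol(B)\,e^{-\delta h}.
\]
\end{prop}

\begin{proof}
We shall choose small numbers $\vartheta>\gamma>\delta$, in this order. In this proof $C$ is independent of $\eta,\vartheta,\gamma,\delta$, whereas $C'$ may depend on $\vartheta$. Implied constants may depend on all four. We may assume that $\|f\|=1$ and that $h$ is large. Put
\begin{gather*}
\Sigma=S\cup\{v:h_v(U')>0\},\\
\Sigma_1=\{v\in\Sigma\setminus S:h_v(Y)=0,\ \vartheta h_v(U')\leq\log q_v\},\qquad\Sigma_2=\Sigma\setminus\Sigma_1.
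\end{gather*}
Since $\sum_{v\in\Sigma\setminus S}\log q_v\leq h$, we have $C^{\#\Sigma}=e^{o(h)}$.

\smallskip
\emph{Step 1. Construction of arcs.}
Let $x\in B$ and $y=\pi x$. We construct arcs $x_v(\tau)$ and polynomial maps $P_v$ into $M$, of degree at most $N_1=N_1(\vartheta)\geq N$, such that
\begin{equation}\label{arc}
\mu(x_v(\tau))\,\sigma(\pi x_v(\tau))=P_v(\tau)\,\sigma(y_v)\,g_v(\tau).
\end{equation}
Here $g_v(\tau)\in G(\cO_v)$ for $v\notin S$, and $|g_v(\tau)-1|_v\ll e^{-\vartheta h/2}$ for $v\in S$.

For $v\notin\Sigma$ take $x_v(\tau)=x_v$ and $P_v=1$. All the matrices in \eqref{arc} are integral by \eqref{formal}.

Let $v\in\Sigma_1$. By \eqref{formal}, $\log\mu(\widetilde x_v(z))$ has coefficients in $\cO_v$ and a pole of order at most $C/\vartheta$. There is a Birkhoff factorization
\[
\mu(\widetilde x_v(z))=m_-(1/z)\,m_+(z),
\]
where $m_+\in M(\cO_v[[z]])$ and $m_-$ is a polynomial map over $\cO_v$ of degree at most $C/\vartheta$ with $m_-(0)=1$. To obtain it, split the logarithm into its polar part $l_-$ and its regular part $l_+$. Then $\exp(-l_-)\mu\exp(-l_+)$ lies in the next term of the lower central series, and the pole order has grown by at most a bounded factor. Repeat this until the series ends. Now put
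\[
P_v(\tau)=m_-(\tau_1/\varpi_v),\qquad x_v(\tau)=\widetilde x_v(\varpi_v/\tau_1).
\]
At these places we use the arc only for $\tau_1\in\cO_v^\times$. Since $h_v(Y)=0$, the map $\sigma\circ\pi$ is integral on $B_v$, so \eqref{arc} holds.

Let $v\in\Sigma_2$. For a small $\rho_v\in F_v^\times$ put $x_v(\tau)=x_v[\rho_v\tau]$. Let $\log P_v$ be the Taylor polynomial of degree $N_1$ of $\log\mu(x_v(\tau))$. Write $\mu_\tau=\mu(x_v(\tau))$ and $\sigma_\tau=\sigma(\pi x_v(\tau))$, and define $g_v$ by \eqref{arc}. Then
\[
g_v(\tau)-1=\sigma_0^{-1}P_v(\tau)^{-1}\bigl(\mu_\tau-P_v(\tau)\bigr)\sigma_\tau+\sigma_0^{-1}(\sigma_\tau-\sigma_0).
\]
By Lemma \ref{taylor}(1) there is a constant $C_1$, depending only on the fixed data, such that
\[
|g_v(\tau)-1|_v\ll\max\bigl(e^{C_1h_v(U')}|\rho_v|_v^{N_1+1},\ e^{C_1h_v(Y)}|\rho_v|_v\bigr),
\]
with implied constant $1$ for $v\notin S$. Take $N_1\geq C_1/\vartheta$, and take $|\rho_v|_v$ as large as possible subject to
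\[
-\log|\rho_v|_v\geq\begin{cases}\vartheta h_v(U')+C_1h_v(Y)&v\notin S,\\ \vartheta h&v\in S.\end{cases}
\]
Then $g_v$ has the required properties. For $v\in\Sigma_2\setminus S$ we have $\log q_v\leq\vartheta h_v(U')+h_v(Y)$, which bounds the loss in rounding to the value group. Since $h(Y)\leq\vartheta h$, we obtain
\begin{equation}\label{radii}
\prod_{v\in\Sigma_2}|\rho_v|_v\gg e^{-C\vartheta h}.
\end{equation}

\smallskip
\emph{Step 2. Reduction to polynomial orbits.}
For fixed $\tau$, the map $x_v\mapsto x_v(\tau)$ preserves $B_v$ and its measure if $v\notin S$. For $v\in S$ it translates the coordinate $w$ by $O(e^{-\vartheta h})$, and both $f$ and the normalized density are Lipschitz in $w$. So we may replace $(\varphi^{M'}-\varphi^M)(x)$ in the integral by the mean of $(\varphi^{M'}-\varphi^M)(x(\tau))$ over $\tau$. The error is $O(\Vol(B)e^{-\vartheta h})$.

Put $\varphi_y(m)=\varphi(m\sigma(y))$ for $m\in[M]$. Conjugation by $\sigma(y_v)$ multiplies norms by at most $e^{Ch_v(Y)}$, up to a constant factor if $v\in S$. So $\varphi_y$ has complexity $O(\Lambda e^{Ch(Y)})$. This is at most $R=e^{\gamma h}$ if $\delta$ is small in terms of $\gamma$. At the finite places of $S$, the elements $g_v(\tau)$ lie in the level subgroup of $\varphi$, because $\Lambda\leq e^{\delta h}$. Hence \eqref{arc} gives
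\[
(\varphi^{M'}-\varphi^M)(x(\tau))=\varphi_y^{M'}(P(\tau))-\int_{[M]}\varphi_y+O(e^{-\vartheta h/3}).
\]

It remains to remove the restriction $\tau_1\in\cO_v^\times$ at the places $v\in\Sigma_1$. There $\varphi_y$ is invariant under $M(\cO_v)$, and $P_v(\tau)\in M(\cO_v)$ when $\tau_1\in\varpi_v\cO_v$. So the integral over $\cO_v^\times$ equals the integral over $\cO_v$ minus $q_v^{-1}$ times the value obtained with $P_v=1$. For $\Sigma'\subset\Sigma_1$, let $P^{\Sigma'}$ be obtained from $P$ by replacing $P_v$ with $1$ for $v\in\Sigma'$. Put $q(\Sigma')=\prod_{v\in\Sigma'}q_v$ and
\[
\mathcal E(x,\Sigma')=\Bigl|\int_\Box\varphi_y^{M'}(P^{\Sigma'}(\tau))\,\mathrm d\tau-\int_{[M]}\varphi_y\Bigr|\leq2.
\]
The integral in the proposition is then
\begin{equation}\label{reduced}
\ll\Vol(B)\,e^{-\vartheta h/3}+2^{\#\Sigma}\sum_{\Sigma'\subset\Sigma_1}\frac1{q(\Sigma')}\int_B\mathcal E(x,\Sigma')\,\mathrm dx.
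\end{equation}

\smallskip
\emph{Step 3. Oscillation.}
Suppose that $\mathcal E(x,\Sigma')>1/R$. Lemma \ref{adelic} gives a nonzero integral $\ell$ of size $O(R^{C'})$ with
\begin{equation}\label{small}
\prod_v\osc_v(\ell\circ P_v^{\Sigma'})\ll R^{C'}.
\end{equation}
We bound this product from below. For $v\in\Sigma_2$, the polynomial $\ell\circ P_v$ is the Taylor polynomial of $u_\ell(x_v[\rho_v\tau])$. So Lemma \ref{taylor}(2) gives
\[
\osc_v(\ell\circ P_v)\geq\Delta_v\,|\rho_v|_v^N\,e^{h_v(u_\ell)}.
\]
For $v\in\Sigma_1$, the polynomial $\ell\circ P_v$ has no constant term, and its value at $\tau_1=1$ is congruent to $u_\ell(x_v)$ modulo $\cO_v$. So $\osc_v(\ell\circ P_v)\geq|u_\ell(x_v)|_v$. Put
\[
\Sigma_\ell(x)=\{v\in\Sigma_1:|u_\ell(x_v)|_v<e^{h_v(u_\ell)}\}.
\]
We have $e^{h_v(u_\ell)}\leq q_v^{C/\vartheta}$ on $\Sigma_1$, and $h_v(u_\ell)=0$ outside $\Sigma$. With \eqref{radii} and $h(u_\ell)\geq\eta h$, this gives
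\[
\prod_v\osc_v(\ell\circ P_v^{\Sigma'})\gg R^{-C'}e^{(\eta-C\vartheta)h}\bigl(q(\Sigma')\,q(\Sigma_\ell(x))\bigr)^{-C/\vartheta}.
\]
Fix $\vartheta$ with $C\vartheta\leq\eta/4$. For all small $\gamma$, comparison with \eqref{small} yields
\begin{equation}\label{large}
q(\Sigma')\,q(\Sigma_\ell(x))\gg e^{\gamma_1h},
\end{equation}
where $\gamma_1=\vartheta\eta/(2C)$ does not depend on $\gamma$.

Fix $\ell$ and $\Sigma''\subset\Sigma_1$. The product of the $q_v$ with $v\mid\Delta(u_\ell)$ is $O(R^{C'})$. By Lemma \ref{probability}, the set of $x\in B$ with $\Sigma_\ell(x)=\Sigma''$ therefore has measure
\[
\ll C^{\#\Sigma}R^{C'}q(\Sigma'')^{-1}\Vol(B).
\]
There are $O(R^{C'})$ choices of $\ell$ and at most $4^{\#\Sigma}$ choices of $(\Sigma',\Sigma'')$. By \eqref{large}, the second term of \eqref{reduced} is thus
\[
\ll C^{\#\Sigma}\bigl(R^{-1}+R^{C'}e^{-\gamma_1h}\bigr)\Vol(B).
\]
Choose $\gamma$ with $C'\gamma\leq\gamma_1/2$, and then choose $\delta$ small. Since $C^{\#\Sigma}=e^{o(h)}$, the proposition follows.
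\end{proof}

\section{Period integrals II}\label{sec:two}

We keep the notation of \S\ref{sec:one} and remove the hypotheses of Proposition \ref{onescale}. Put
\[
h(U'/Y)=\inf\{h(u):u\in F[U']\setminus F[Y]\}.
\]
Some generator of $F[U']$ is not in $F[Y]$, so $h(U'/Y)\leq h(U')$.

\subsection{Induction on quotients}

\begin{prop}\label{allscales}
There are $C,\delta>0$ such that, for all $B$, $f$ and $\varphi$,
\[
\int_{U(\bA)}f\cdot(\varphi^{M'}-\varphi^M)\ll\|f\|\Vol(B)\,\Lambda^Ce^{Ch(Y)-\delta h(U'/Y)}.
\]
\end{prop}
\begin{proof}
We use induction on $\dim U'-\dim Y$. We first build a tree of quotients of $U'$, with root $Y$, which does not depend on $S$ or $B$. Let $Y_1=M_1\backslash G$ be a vertex other than $U'$. Choose one function $u$ in each of the finitely many classes of functions $u_\ell$ attached to the pair $(U',Y_1)$. By Lemma \ref{quotient}, $F[Y_1]$ and the translates of $u$ generate the coordinate ring of a quotient $Y_2$ of $U'$. These $Y_2$ are the children of $Y_1$.

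Since $u\notin F[Y_1]$, the dimension increases along each edge. So the tree is finite, of depth at most $r$. By Corollary \ref{poles}(2) there is $C_0\geq1$ such that
\[
h(Y_2)\leq C_0\bigl(h(Y_1)+h(u)\bigr)
\]
for every edge and every cell.

Put $\delta_r=1/2$. For $j=r-1,\dots,0$ put $\eta_j=\delta_{j+1}/(2C_0)$. Choose $\delta_j\leq\eta_j$ so that Proposition \ref{onescale} holds with $(\eta_j,\delta_j)$ for all the pairs $(U',Y_1)$ above.

Let $h=h(U')$. If $h=0$ or $h(Y)+\log\Lambda>\delta_0h$, the assertion is trivial for $C\geq1/\delta_0$ and $\delta\leq1$. Otherwise we walk down the tree, keeping the inequality
\[
h(Y_j)+\log\Lambda\leq\delta_jh
\]
at depth $j$. This inequality implies $Y_j\neq U'$. If some nonzero $u_\ell$ attached to $(U',Y_j)$ has $h(u_\ell)<\eta_jh$, then so does the chosen function in its class. The corresponding child satisfies the inequality at depth $j+1$, because $C_0(\delta_j+\eta_j)\leq\delta_{j+1}$.

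The walk therefore ends at a vertex $Y_j=M_j\backslash G\neq U'$ at which Proposition \ref{onescale} applies. That proposition bounds the integral of $f\cdot(\varphi^{M'}-\varphi^{M_j})$ as required. If $Y_j\neq Y$, we bound the integral of $f\cdot(\varphi^{M_j}-\varphi^M)$ by the induction hypothesis, using $h(Y_j/Y)\geq h(U'/Y)$. Only finitely many pairs occur in the whole induction, as Notation \ref{convention} requires.
\end{proof}

\subsection{Rational points in a cell}
For a quotient $\pi:U\to Y$, let $\pi_*f$ be the integral of $f$ along the fibres of $U(\bA)\to Y(\bA)$. Put
\[
\sS_Y(f)=\sum_{y\in Y(F)}\pi_*f(y).
\]
Thus $\sS_U(f)=\sum_{x\in U(F)}f(x)$, and $\sS_Y(f)=\int f$ when $Y$ is a point.

\begin{theo}\label{cellcount}
For every quotient $Y$ we have $\sS_Y(f)\ll\|f\|\Vol(B)$. For every pair of distinct quotients $U'\to Y$ there are $C,\delta>0$ such that
\[
\sS_{U'}(f)-\sS_Y(f)\ll\|f\|\Vol(B)\,e^{Ch(Y)-\delta h(U'/Y)}.
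\]
Both bounds are uniform in the cell $B$ and the test function $f$.
\end{theo}
\begin{proof}
For small $\rho>0$ choose $\psi\geq0$ on $G(\bA)$ with integral $1$, supported where $|g-1|_v\leq\rho$ for all $v\in S$. We take for $\psi$ the product of a scaled bump function on $G(F_\infty)$, normalized indicator functions of congruence subgroups at the finite places of $S$, and the indicator function of $\sK^S$. Then $\varphi(g)=\sum_{\gamma\in G(F)}\psi(\gamma g)$ is $O(\rho^{-C})$ times a $\sK^S$-invariant function of complexity $O(\rho^{-C})$. Put $f_\psi(x)=\int f(xg)\psi(g)\,\mathrm dg$. Since $Y(F)=M(F)\backslash G(F)$, unfolding gives
\begin{equation}\label{unfold}
\sS_Y(f_\psi)=\int_{Y(\bA)}\pi_*f\cdot\varphi^M=\int_{U(\bA)}f\cdot\varphi^M.
\end{equation}
This identity holds for every bounded measurable $f$ of compact support.

Let $B^{(k)}$ be obtained from $B$ by replacing $\rho_0$ with $k\rho_0$. By \eqref{action}, for $\rho$ at most a fixed $\rho_1>0$ we have
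\[
|f_\psi-f|\ll\rho\,\|f\|\,\mathbf 1_{B^{(2)}},\qquad\mathbf 1_{B^{(2)}}\leq(\mathbf 1_{B^{(3)}})_\psi.
\]
The second inequality and \eqref{unfold}, with $\rho=\rho_1$, give
$\sS_Y(\mathbf 1_{B^{(2)}})\ll\Vol(B^{(3)})\ll\Vol(B)$.
This proves the first assertion. It also shows that $\sS_Y(f_\psi)-\sS_Y(f)\ll\rho\|f\|\Vol(B)$, and likewise for $U'$. Now \eqref{unfold} and Proposition \ref{allscales} give
\[
\sS_{U'}(f)-\sS_Y(f)\ll\|f\|\Vol(B)\bigl(\rho+\rho^{-C}e^{Ch(Y)-\delta h(U'/Y)}\bigr).
\]
Take $\rho=\rho_1e^{-\delta h(U'/Y)/(C+1)}$ and rename $\delta$.
\end{proof}

\section{Proof of main results}

\subsection{Proof of Theorem \ref{main1}}
Cover $\Omega$ by the interiors of finitely many sets $\prod_{v\in S}B_v(\xi_v)$, and take a subordinate Lipschitz partition of unity. Apply Theorem \ref{cellcount} to each piece, with $U'=U$ and $Y$ a point. Since $h(Y)=0$ and $h(U/Y)\geq\log Q(\bc)$, we obtain the upper bound.

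For the lower bound put $Q=Q(\bc)$. The minimum defining $Q$ is attained by one of the fixed submersions $u=u_i$ of Corollary \ref{poles}(3). By \eqref{formal}, the values of $u$ on $U(F)_\bc$ lie in a fractional ideal which is a union of $Q$ cosets of $\cO_{F,S}$. As $\cO_{F,S}$ is discrete in $F_S$, the set $\Xi=u(U(F)_\bc\cap\Omega)$ has $O(Q)$ elements.

Fix an archimedean place $v$ and a nonzero Lipschitz function $f_1\geq0$ supported in $\Omega$. Put
\[
f(x)=f_1(x)\min\bigl(1,\operatorname{dist}(u(x_v),\Xi)\bigr),
\]
where the distance is taken in $F_v$. Then $\|f\|\ll1$, and $f$ vanishes on $U(F)_\bc$. Since $u$ is a submersion, for $0<\eta<1$ the set of $x\in\Omega$ at which the distance is at most $\eta/Q$ has measure $O(\eta)$. Taking $\eta$ small and fixed, we obtain $\int f\gg1/Q$. \qed

\subsection{Proof of Theorem \ref{main2}}
Call a type $(Z,\bn)$ \emph{admissible} if $\bn\in\fM$. Put $\beta(s)=(s\lambda_\alpha-\kappa_\alpha+1)_\alpha$. Let $a$ be the supremum in \eqref{defa}. It is the least number such that $\langle\beta(a),\bn\rangle\geq1$ for all nontrivial admissible types.

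We have $a>0$ by Corollary \ref{poles}(4). All coordinates of $\beta(a)$ are positive, because $\fM$ is proper. So only finitely many types have $\langle\beta(a),\bn\rangle$ below a given bound. The value $1$ is attained by an admissible type, since otherwise we could decrease $a$. Thus $\cC$ is finite and nonempty, and there is $\eta_0>0$ such that
\begin{equation}\label{gap}
\langle\beta(a),\bn\rangle\geq1+\eta_0\qquad\text{for all nontrivial admissible types outside }\cC.
\end{equation}

For Campana, Darmon and weak Campana points, every nonzero $\bn\in\fM$ satisfies $\sum n_\alpha/m_\alpha\geq1$, and $\fM$ contains $m_\alpha$ times the $\alpha$-th basis vector. The condition on $a$ is therefore that $\beta_\alpha(a)\geq1/m_\alpha$ for all $\alpha$, which gives the value in \eqref{campana}. The set $\cC$ consists of the admissible types with $\sum n_\alpha/m_\alpha=1$ which involve only indices with $a\lambda_\alpha=\kappa_\alpha-\varepsilon_\alpha$. For Campana points this gives the value of $b$ in \eqref{campana}. In that case a function in $F[Y_\cC]$ has its poles in the support of the effective divisor $\sum(a\lambda_\alpha-\kappa_\alpha+\varepsilon_\alpha)D_\alpha$. So it is constant if that divisor is rigid.

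\subsubsection{Decomposition of the height zeta function}
For $I\subset\cC$, Lemma \ref{quotient} and Corollary \ref{poles}(2) give a quotient $Y_I$ with
\[
F[Y_I]=\{u\in F[U]:d_c(u)=0\text{ for all }c\in I\}.
\]
Take $S$ large enough for all pairs of these quotients. We also require that the local height is $q_v^{\langle\lambda,\bn_v(x)\rangle}$ for $v\notin S$, and that some $x_0\in U(F)_\fM$ is integral outside $S$. Put
\[
\sA_I(f)=\sum_{I\subset J\subset\cC}(-1)^{\#(J\setminus I)}\,\sS_{Y_J}(f).
\]
Since $Y_\varnothing=U$, we have $\sS_U=\sum_{I\subset\cC}\sA_I$.

Let $B$ be a cell with types $c_v=(Z_v,\bn_v)$. Put
\[
g_c=\sum_{v\notin S,\ c_v=c}\log q_v\quad(c\in\cC),\qquad
g_0=\sum_{v\in S}|\bn_v|+\sum_{v\notin S,\ c_v\notin\cC}|\bn_v|\log q_v.
\]

\begin{lemm}\label{alternating}
For every $\eta>0$ there is $\delta_1>0$ such that, if $g_c=0$ for all $c\in I$, then
\[
\sA_I(f)\ll\|f\|\Vol(B)\exp\Bigl(\eta g_0-\delta_1\sum_{c\in\cC}g_c\Bigr).
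\]
\end{lemm}
\begin{proof}
Theorem \ref{cellcount} gives the trivial bound $\sA_I(f)\ll\|f\|\Vol(B)$. So we may assume that $g=\max_{c\in\cC}g_c$ is positive. Let $\vartheta\in(0,1)$. For some $k$ with $1\leq k\leq b$, the interval $(\vartheta^{k+1}g,\vartheta^kg]$ contains no $g_c$. The set $J_0=\{c:g_c>\vartheta^kg\}$ is nonempty and disjoint from $I$. Hence
\[
\sum_{J\supset I}(-1)^{\#(J\setminus I)}\,\sS_{Y_{J\cup J_0}}(f)=0.
\]
By Corollary \ref{poles}(1), $h(Y_{J\cup J_0})\ll g_0+\vartheta^{k+1}g$. A function in $F[Y_J]\setminus F[Y_{J\cup J_0}]$ has $d_c\geq1$ for some $c\in J_0$. So either $Y_J=Y_{J\cup J_0}$, or $h(Y_J/Y_{J\cup J_0})\geq\vartheta^kg$. Theorem \ref{cellcount} now gives
\[
\sA_I(f)\ll\|f\|\Vol(B)\exp\bigl(Cg_0+C\vartheta^{k+1}g-\delta\vartheta^kg\bigr),
\]
with $C$ and $\delta$ independent of $\vartheta$. Fix $\vartheta\leq\delta/(2C)$, so that the exponent is at most $Cg_0-\delta\vartheta^bg/2$. A weighted geometric mean of this bound and the trivial bound gives the lemma.
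\end{proof}

We cut $U(F_v)$ into pieces for each $v\in S$. Start from a finite Lipschitz partition of unity on $X(F_v)$. We choose it so that each member is supported in some $\Omega_{W,v}$ and $t$ is injective near its support. Multiply each member by the pullback under $t$ of a partition of unity on $(F_v^\times)^r$. For the latter, take the translates under a cocompact lattice of finitely many Lipschitz functions with small support.

Taking products over $v\in S$, we obtain a partition of unity $(\chi_j)$ on $U(F_S)$. Each $\chi_j\geq0$ is supported in a set $\prod_{v\in S}B_v(\xi_{j,v})$ and has bounded Lipschitz norm in the coordinates $w$. The number of $j$ with $\sum_{v\in S}|\bn_v|\leq R$ grows at most polynomially in $R$.

For a cycle $\bc$ of admissible types, let $B_{j,\bc}$ be the resulting cell. Let $f_{j,\bc,s}$ be the restriction of $\chi_j\mathbf 1_\fM\sH^{-s}$ to it. At $v\in S\setminus S_0$, the multiplicities $\bn_v(x)$ differ from the valuations of the $t_i(x)$ by functions which are locally constant on $W(F_v)$. So $\mathbf 1_\fM$ is constant on balls of a fixed radius in the coordinates $w$. At $v\in S$, the local height is a product of powers of the $|t_i|_v$ and a smooth positive function. Hence $f_{j,\bc,s}$ is a test function. By \eqref{volume}, for $\Re s$ bounded and $\beta(\Re s)$ positive,
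\begin{equation}\label{mass}
\|f_{j,\bc,s}\|\Vol(B_{j,\bc})\ll(1+|s|)\prod_{v\in S}e^{-\langle\beta(\Re s),\bn_v\rangle}\prod_{v\in|\bc|}Cq_v^{-\langle\beta(\Re s),\bn_v\rangle},
\end{equation}
where $|\bc|$ is the set of places at which $\bc$ is nontrivial. For $\Re s>a$ the right side is summable over $j$ and $\bc$. By the first bound in Theorem \ref{cellcount}, the following series therefore converge absolutely there:
\[
\sZ(s)=\sum_{x\in U(F)_\fM}\sH(x)^{-s}=\sum_{I\subset\cC}\sZ_I(s),\qquad
\sZ_I(s)=\sum_{j,\bc}\sA_I(f_{j,\bc,s}).
\]

\subsubsection{Euler products}
For $c=(Z,\bn)\in\cC$, let $F_c$ be the algebraic closure of $F$ in $F(Z)$, and put
\[
s_c=\langle\beta(s),\bn\rangle=1+(s-a)\langle\lambda,\bn\rangle.
\]
Let $\zeta_I(s)=\prod_{v\notin S}\zeta_{I,v}(s)$ be the product of the Dedekind zeta functions $\zeta_{F_c}(s_c)$ over $c\in I$, with the factors above $S$ removed.

\begin{prop}\label{continuation}
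There is $\delta>0$ such that $\sZ_I(s)/\zeta_I(s)$ extends holomorphically to $\Re s>a-\delta$ and is $O(1+|s|)$ in vertical strips. For $I=\cC$, its value at $s=a$ is positive.
\end{prop}
\begin{proof}
Let $J\supset I$ and $v\notin S$, and let $c$ be trivial or in $I$. By \eqref{formal}, $B_v(c)$ maps into $Y_J(\cO_v)$, which is a single $G(\cO_v)$-orbit of volume $1$. So the fibre integral of the indicator function of $B_v(c)$ is $\Vol B_v(c)$ times the indicator function of $Y_J(\cO_v)$. Consequently, replacing the trivial type at $v$ by $c=(Z,\bn)\in I$ multiplies $\sA_I(f_{j,\bc,s})$ by $\Vol B_v(c)\,q_v^{-s\langle\lambda,\bn\rangle}$. Put
\[
E_{I,v}(s)=1+\sum_{c=(Z,\bn)\in I}\Vol B_v(c)\,q_v^{-s\langle\lambda,\bn\rangle}.
\]
For $\Re s>a$ we obtain
\begin{equation}\label{factor}
\frac{\sZ_I(s)}{\zeta_I(s)}=\sideset{}{'}\sum_{j,\bc}\sA_I(f_{j,\bc,s})\,\Pi_\bc(s),\qquad
\Pi_\bc=\prod_{v\in|\bc|}\frac1{\zeta_{I,v}}\prod_{v\notin S\cup|\bc|}\frac{E_{I,v}}{\zeta_{I,v}},
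\end{equation}
where the sum is restricted to the cycles containing no type from $I$.

By the Lang--Weil estimates, $\#Z^\circ(k_v)q_v^{-\dim Z}$ equals the number of places of $F_c$ of degree one over $v$, up to $O(q_v^{-1/2})$. So \eqref{volume} gives $E_{I,v}/\zeta_{I,v}=1+O(q_v^{-5/4})$ when all $\Re s_c>3/4$. In this region $\Pi_\bc$ is holomorphic and $O(C^{\#|\bc|})$.

Now apply Lemma \ref{alternating} and \eqref{mass} to \eqref{factor}. For small $\eta$ and $\delta$, and $\Re s>a-\delta$, the sum over $j$ converges. The sum over $\bc$ is majorized by
\[
\prod_{v\notin S}\Bigl(1+C\sum_{c\in\cC}q_v^{-\Re s_c-\delta_1}+C\sum_{(Z,\bn)}q_v^{-\langle\beta(\Re s),\bn\rangle+\eta|\bn|}\Bigr),
\]
where the last sum runs over the types in \eqref{gap}. We have $|\bn|\ll\langle\beta(a),\bn\rangle$. So that sum is $O(q_v^{-1-\eta_0/2})$ if $\eta$ and $\delta$ are small. Fix such an $\eta$, and then take $\delta$ small in terms of $\delta_1$. The product converges uniformly, which proves the first assertion.

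For $I=\cC$ we have $\sA_\cC=\sS_{Y_\cC}$, and $\Pi_\bc(a)>0$. So all terms of \eqref{factor} are nonnegative at $s=a$. A term with $\bc$ trivial and $\chi_j(x_0)>0$ is positive.
\end{proof}

Thus $\sZ(s)$ extends meromorphically to $\Re s>a-\delta$, with polynomial growth in vertical strips. Its only pole is at $s=a$. This pole has order exactly $b$, and only $\sZ_\cC$ contributes to its leading coefficient. For $\Re s>a$ we have
\[
\sZ_\cC(s)=\sum_{y\in Y_\cC(F)}\int_{U_y(\bA)}\mathbf 1_\fM\,\sH^{-s}.
\]
The derivation of \eqref{factor} applies to each $y$ separately. Since $\sH$ is bounded below, for $a\leq s\leq a+1$ the terms $\pi_*f_{j,\bc,s}(y)\,\Pi_\bc(s)$ are $O(C^{\#|\bc|}\pi_*f_{j,\bc,a}(y))$. This bound is summable over $j$, $\bc$ and $y$, by the proof above. By dominated convergence, $\lim_{s\to a}(s-a)^b\sZ(s)=\Theta$.

We finish with the Tauberian theorem of \cite[Appendice A]{CLT01}, in the following form. Let a Dirichlet series with nonnegative coefficients converge for $\Re s>a>0$. Suppose that it extends to a larger half-plane with polynomial growth in vertical strips, and that its only pole there is at $a$, of order $b$ and with leading coefficient $\Theta$. Then its counting function is $T^aP(\log T)+O(T^{a-\delta})$ for some $\delta>0$, where $P$ has degree $b-1$ and leading coefficient $\Theta/(a\,(b-1)!)$. This proves Theorem \ref{main2}. \qed

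\subsection{Proof of Theorem \ref{main3}}
Let $G=U$ be the Heisenberg group over $\bQ$, with coordinates $x,y,z$, where $z$ is the corner entry. A two-sided translation adds constants to $x$ and $y$, and it adds an affine function of $x$ and $y$ to $z$. Let $W=\Spec\bQ[t,u^{\pm1},w]$. The formulas
\[
x=u\,t^{-d},\qquad y=\Bigl(\frac{u-1}t\Bigr)^d+w,\qquad z=u^2\,t^{-2d-1}
\]
identify $W\setminus\{t=0\}$ with $\{xz\neq0\}\subset G$, with $t=x^2/z$ and $u=xt^d$.

In the local ring of the divisor $t=0$, a translation multiplies $x$ and $z$ by elements congruent to $1$ modulo $t^d$. The same then holds for $t$ and $u$, and so $w$ changes by an element of that ring. Hence the order along $t=0$ is invariant under two-sided translations.

Choose a power $\phi$ of $xz$ such that $\phi t$, $\phi u^{\pm1}$ and $\phi w$ lie in $\bQ[G]$. Let $V$ be the span of the translates of these functions and of $\phi,1,x,y,z$. On $W$, the function $\phi$ is a unit times a power of $t$, and no element of $V$ has a larger pole along $t=0$. So $\phi^{-1}V$ lies in $\bQ[W]$ and generates it. The closure of $G$ in $\mathbb P(V^*)$ is thus a biequivariant compactification which contains $W$ as an open subset, with boundary $t=0$ there. Equivariant resolution of singularities gives a smooth projective biequivariant compactification $X$ with strict normal crossings boundary, without changing $G\cup W$. Let $D_\alpha$ be the closure of $\{t=0\}$.

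Let $p\notin S$ be a large prime. Let $\bc$ prescribe contact of order one with $D_\alpha$ alone at $p$, and let it be trivial elsewhere. Every nonconstant affine function of $x$ and $y$ has a pole of order $d$ along $D_\alpha$. By the proof of Corollary \ref{poles}(3), $Q(\bc)=p^d$.

Among the $O(p^2)$ points of $D_\alpha^\circ(\mathbb F_p)$ there are $p$ points in $W$ with $u=1$. On the part of $B_p(c_p)$ above them we have $y\in\bZ_p$. So the part of $B_p(c_p)$ on which $y\in\bZ_p$ is a union of $\gg\Vol(\bc)/p$ cosets of $G(\bZ_p)$. By strong approximation and the compactness of $[G]$, each coset of $\sK^S$ contains a rational point whose $S$-component lies in a fixed compact set $\Omega_0$. We obtain $\gg\Vol(\bc)/p$ points of $U(\bQ)_\bc\cap\Omega_0$ with $y\in\bZ_S$. Their coordinates $y$ lie in a finite set $\Xi$ independent of $p$.

Fix a Lipschitz function $f_1\geq0$ with compact support $\Omega$ which equals $1$ on $\Omega_0$. For $0<\eta<1$ put
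\[
f=f_1\cdot\max\Bigl(0,\ 1-\frac p\eta\operatorname{dist}(y_\infty,\Xi)\Bigr).
\]
The sum of $f$ over $U(\bQ)_\bc$ is $\gg\Vol(\bc)/p$, while $\int f\ll\eta/p$ and $\|f\|\ll p/\eta$. Taking $\eta$ small and fixed gives $\Disc_\Omega(\bc)\gg p^{-2}=Q(\bc)^{-2/d}$. Letting $p\to\infty$, we conclude that $\delta\leq2/d$. \qed

\end{document}
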